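\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\title[The full dry Martini menu]{Open and Collapsed Gaps of Magnetic Operators and Quantum Walks:\\ The Full Dry Martini Menu}
\author{Claude}
\date{Autonomous unpublished manuscript}

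\begin{document}
\begin{abstract}
We decide, label by label, which spectral gaps are open for every magnetic Hamiltonian on $\Z^2$ with nearest and next-nearest neighbor hopping, for arbitrary complex amplitudes and every irrational flux. A gap collapses precisely when an explicit resonance holds between the roots of two quadratic polynomials. The classification of Borgnia, Faust and Li for the unitary almost Mathieu operator is a special case. It extends to walks with a biased coin, for which gaps collapse at an interior value of the shift coupling and all gaps are open at the extreme value. We also settle the Dry Ten Martini Problem for the extended Harper model, including the self-dual region, and show that one of the four parity classes of labels is missing on the isotropic triangular and honeycomb lattices. The proof combines monotonicity of gap heights with a product formula at small coupling and a winding-number obstruction.
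\end{abstract}
\maketitle

\section{Introduction}
Kac's ``Ten Martini Problem'' asks whether the almost Mathieu operator (AMO)
\[
 (Hu)_k=u_{k+1}+u_{k-1}+2\lambda\cos2\pi(x+k\alpha)\,u_k,\qquad \lambda>0,\quad\alpha\in\R\setminus\mathbb Q,
\]
has Cantor spectrum. Its ``dry'' version \cite{Simon} asks whether each value allowed by the Gap Labeling Theorem belongs to a gap of positive length. Avila and Jitomirskaya \cite{AJ09} answered the first question. After the partial results \cite{CEY,Puig,AJ10}, the second was answered by Avila, You and Zhou \cite{AYZ} for $\lambda\neq1$. The case $\lambda=1$ is due to Borgnia and Faust \cite{BF} and to Avila, You and Zhou; see the account in \cite{GJY}. For analytic Schr\"odinger operators the dry statement holds at noncritical Type~I energies \cite{LXZ,Ge}, and it can fail outside that class \cite{LWWZ,GJY}.

Less is known when the hopping also oscillates. For the extended Harper model \cite{Thouless,AJM}, Han \cite{Han} studied the two non-self-dual regions at frequencies with $\beta(\alpha)=0$, where $\beta$ is the exponential growth rate $\limsup q_n^{-1}\log q_{n+1}$ of the continued-fraction denominators. We know of no solution of the dry problem for this model in the self-dual region or at the remaining frequencies. For the unitary almost Mathieu operator (UAMO) of \cite{CFO}, Cedzich and Li \cite{CL} treated noncritical couplings and Diophantine frequencies. Borgnia, Faust and Li \cite{BFL} then obtained the complete answer: all gaps are open when both couplings are below $1$, and exactly the odd ones are open when a coupling equals $1$.

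We solve the problem for a class of operators that contains all three models. The exception found in \cite{BFL} turns out to be one instance of a general resonance.

\medskip
Throughout, $\alpha$ is an irrational real number, $\T=\R/\Z$, and
\[
 e(x)=e^{2\pi ix},\qquad\omega=e^{\pi i\alpha}.
\]
Let $c\not\equiv0$ be a complex and $v$ a real trigonometric polynomial, both of degree at most one. On $\ell^2(\Z)$ consider
\begin{equation}\label{eq:H}
 (H_xu)_k=c\bigl(x+k\alpha+\tfrac\alpha2\bigr)u_{k+1}
 +\overline{c\bigl(x+k\alpha-\tfrac\alpha2\bigr)}\,u_{k-1}+v(x+k\alpha)u_k .
\end{equation}
This is the Fourier reduction of the general magnetic Hamiltonian on $\Z^2$ with flux $\alpha$ and complex hopping to the eight nearest sites. The spectrum $\Sigma$ does not depend on $x$ and is the support of $dN$, where $N$ is the integrated density of states. On a bounded gap, $N$ equals a \emph{label}
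\[
 m\alpha+n\in(0,1),\qquad m,n\in\Z,\quad m\ne0;
\]
see \cite{Bel,DFZ}. A label is \emph{open} if it is the value of $N$ on a gap, and \emph{collapsed} otherwise.

Factoring $c$ and reflecting roots in the unit circle, we can write
\begin{equation}\label{eq:data}
 |c(x)|=\Lambda\,|1-\sigma_1e(x)|\,|1-\sigma_2e(x)|,\qquad
 v(x)=v_0+\Lambda\bigl(b\,e(x)+\bar b\,e(-x)\bigr),
\end{equation}
with $\Lambda>0$ and $|\sigma_1|,|\sigma_2|\le1$. Define $\tau_1,\tau_2$, $\tau^\flat$ and $J_m$ by
\begin{gather}
 X^2+bX+\sigma_1\sigma_2=(X-\tau_1)(X-\tau_2),\qquad|\tau_1|\ge|\tau_2|,\qquad
 \tau^\flat=\frac{\tau_1}{\max\{1,|\tau_1|\}},\label{eq:tau}\\
 J_m=\{\,|m|-1,\ |m|-3,\ \dots,\ 1-|m|\,\}.\notag
\end{gather}

\begin{theorem}\label{thm:main}
Let $\alpha$ be irrational, and suppose that $|c|$ and $v$ are not both constant. The label $m\alpha+n$ is collapsed if and only if
\begin{equation}\label{eq:res}
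 \tau^\flat=(-1)^n\omega^{j}\sigma_i\neq0\qquad\text{for some }i\in\{1,2\}\text{ and some }j\in J_m .
\end{equation}
\end{theorem}

There is no arithmetic condition on $\alpha$, no restriction to a noncritical regime, and $c$ may vanish on $\T$. The AMO has $\sigma_1=\sigma_2=0$, so \eqref{eq:res} never holds for it.

\begin{corollary}\label{cor:cantor}
Under the same hypotheses, at least two of the four classes of $(m,n)$ modulo $2$ consist entirely of open labels, and $\Sigma$ is a Cantor set.
\end{corollary}

We turn to quantum walks. For $0<\lambda\le1$ put $\lambda'=\sqrt{1-\lambda^2}$. On $\ell^2(\Z;\C^2)$ let $W=S_\lambda Q$, where
\[
 (S_\lambda u)^+_k=\lambda u^+_{k-1}-\lambda'u^-_k,\qquad
 (S_\lambda u)^-_k=\lambda u^-_{k+1}+\lambda'u^+_k,
\]
and the coin $Q$ acts at site $k$ by the value at $x+k\alpha$ of
\[
 \begin{pmatrix}\varrho&-f\\ f&\bar\varrho\end{pmatrix},\qquad
 f(x)=\mu_0+\mu_1\sin2\pi x,\qquad \mu_1>0,\quad|\mu_0|+\mu_1\le1 .
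\]
Here $\varrho$ is any continuous function with $|\varrho|^2=1-f^2$. The UAMO with couplings $(\lambda_1,\lambda_2)$ is the unbiased case $\lambda=\lambda_1$, $\mu_0=0$, $\mu_1=\lambda_2$.

Let $\nu$ be the density of states of $W$. As in \cite{BFL}, the value of a gap is $\rho(\theta)=\nu\{e^{it}:0<t\le\theta\}$ modulo one, for $e^{i\theta}$ in the gap. The two permitted values of winding number $m$ are $m\alpha/2$ and $(m\alpha+1)/2$. Define $a,\kappa_\pm,\kappa_0\in(0,1]$ by
\[
 a=\frac{\lambda}{1+\lambda'},\qquad
 \kappa_\pm+\frac1{\kappa_\pm}=\frac{2(1\pm\mu_0)}{\mu_1},\qquad
 \kappa_0=\min\Bigl\{1,\frac{\sqrt{\kappa_+\kappa_-}}{a}\Bigr\}.
\]

\begin{theorem}\label{thm:walk}
Let $\alpha$ be irrational and $m\in\Z$.
\begin{enumerate}[(i)]
\item The value $m\alpha/2$ is collapsed if and only if $m$ is even and $\kappa_0=\kappa_+$.
\item The value $(m\alpha+1)/2$ is collapsed if and only if $m$ is even and $\kappa_0=\kappa_-$.
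\end{enumerate}
\end{theorem}

When $\mu_0=0$ we have $\kappa_+=\kappa_-$, and both conditions reduce to $m$ even and $\max\{\lambda_1,\lambda_2\}=1$. This is \cite[Theorem~1.2]{BFL}. A bias changes the picture. If $\mu_0>0$, then all gaps are open at $\lambda=1$. The values in (ii) with even $m$ collapse instead at the interior coupling $a=\sqrt{\kappa_+/\kappa_-}$.

Theorem~\ref{thm:main} also covers the standard planar lattices. The magnetic translations $T_{st}$ used below are defined in \eqref{eq:weyl}.

\begin{corollary}\label{cor:lattices}
Let $\alpha$ be irrational.
\begin{enumerate}[(i)]
\item \emph{Extended Harper model.} Let $c(x)=\lambda_1e(-x)+\lambda_2+\lambda_3e(x)$ and $v(x)=2\cos2\pi x$, with $\lambda_1,\lambda_3\ge0$ and $\lambda_2>0$. Put $M=\max\{1,\lambda_2\}$ and $\mu=\min\{1,\lambda_2\}$, and let $\xi_1,\xi_2$ be the roots of
\[
 X^2-\min\{M,\lambda_1+\lambda_3\}X+\lambda_1\lambda_3 .
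\]
The label $m\alpha+n$ is collapsed if and only if $\xi_1\omega^j+\xi_2\omega^{-j}=(-1)^n\mu$ for some $j\in J_m$.
\item \emph{Honeycomb lattice.} Let $D=t_1+t_2T_{10}+t_3T_{01}$ with $t_1\ge t_2\ge t_3>0$, so that the honeycomb Hamiltonian is $\left(\begin{smallmatrix}0&D\\D^*&0\end{smallmatrix}\right)$. The label $m\alpha+n$ of $D^*D$ is collapsed if and only if $t_1=t_2$ and both $m$ and $n$ are even.
\end{enumerate}
\end{corollary}

Thus the extended Harper model has all gaps open except on countably many surfaces of couplings. On the self-dual surface $\lambda_2=1\le\lambda_1+\lambda_3$, every label with $m$ odd and $n$ even is collapsed. For the isotropic triangular lattice, $(\lambda_1,\lambda_2,\lambda_3)=(1,1,0)$, these are all the collapsed labels. Irregular Chern numbers at rational flux have been observed numerically on triangular and honeycomb lattices \cite{AKY,AEG}. Cantor spectrum for the isotropic honeycomb lattice was proved in \cite{BHJ}.

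\begin{remark}
On a null set of couplings, Corollary~\ref{cor:lattices}(i) disagrees with \cite[Theorem~1.1]{Han}, which asserts that all gaps are open throughout the non-self-dual regions. An example is $\lambda_1+\lambda_3=1<\lambda_2$. The proof in \cite{Han} rules out conjugacy to $\pm I$, a step which in Puig's method rests on simplicity of the dual eigenvalues. In our example the dual hopping is proportional to $\lambda_1e(-x)+1+\lambda_3e(x)$ and vanishes at $x=\frac12$. At the resonant phase $\frac{1-\alpha}2$ the dual operator is therefore the direct sum of two mirror-image half-line operators, and each of its eigenvalues is double.
\end{remark}

Our proof that gaps are open follows the plan of \cite{BF,BFL}: find a gap at small coupling, then continue it using monotonicity of its height. The sector parity argument in Section~\ref{sec:mono} is theirs, in the form given in \cite[Section~4]{BFL}; we check that it works for arbitrary complex amplitudes. The finite perturbation scheme in Section~\ref{sec:seeds} and the reduction of the walk in Section~\ref{sec:walk} also follow \cite{BFL}.

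Three ingredients are added. First, a normal form places every operator \eqref{eq:H} on a path along which the height is monotone. Second, a real gauge factors the resonant coefficient completely. It is a difference analogue of the transformation behind Ince's coexistence theorem \cite[Chapter~7]{MW}, and a related formal gauge appears in \cite[Appendix~B]{BFL}. Third, a winding number shows that each zero of this coefficient closes the gap at all couplings, in the spirit of the topological test for degeneracies in \cite{HLH}. This replaces the half-period symmetry used in \cite{BFL}, which is absent in general. We do not estimate gap lengths or treat rational flux.

Section~\ref{sec:normal} gives the normal form and identifies the spectrum as the zero set of the height. Section~\ref{sec:seeds} constructs seed gaps, and Section~\ref{sec:mono} proves monotonicity. These are combined in Section~\ref{sec:proof} to prove Theorem~\ref{thm:main}. Section~\ref{sec:walk} contains the applications.

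\section{The normal form}\label{sec:normal}

\subsection{Magnetic representation}
For $(s,t)\in\Z^2$ define the unitary family
\begin{equation}\label{eq:weyl}
 (T_{st}u)_k=e\bigl(t(x+k\alpha+s\alpha/2)\bigr)u_{k+s}.
\end{equation}
Then $T_{st}^*=T_{-s,-t}$ and
\begin{equation}\label{eq:product}
 T_{st}T_{jk}=\omega^{sk-tj}\,T_{s+j,t+k}.
\end{equation}
These families generate the rotation algebra $\mathcal A$. Its faithful trace is $\tr X=\int_\T\langle\delta_0,X_x\delta_0\rangle\,dx$, and $\tr T_{st}=\delta_{s0}\delta_{t0}$. The family \eqref{eq:H} is
\begin{equation}\label{eq:stencil}
 H=\sum_{|s|,|t|\le1}c_{st}T_{st},\qquad c_{-s,-t}=\overline{c_{st}},
\end{equation}
where $c=\sum_tc_{1t}e(tx)$ and $v=\sum_tc_{0t}e(tx)$. Its spectrum in $\mathcal A$ is $\Sigma$, and $\int F\,dN=\tr F(H)$ for continuous $F$.

We use three elementary facts. A diagonal unitary conjugation shows that $N$ depends only on $|c|$ and $v$. The measure $dN$ is weakly continuous in the coefficients. Finally, \emph{labels are stable}: if $E\notin\Sigma$, then under small changes of $E$ and of the coefficients, $E$ stays outside the spectrum and $N(E)$ does not change. Indeed, nearby spectral projections in $\mathcal A$ are unitarily equivalent.

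For $\sigma=(\sigma_1,\sigma_2)$, let $H(\sigma,b)$ be the operator \eqref{eq:stencil} with
\begin{equation}\label{eq:normal}
 c_{1,-1}=1,\qquad c_{10}=-(\sigma_1+\sigma_2),\qquad c_{11}=\sigma_1\sigma_2,\qquad c_{01}=b,\qquad c_{00}=0 .
\end{equation}
Its hopping is $c(x)=e(-x)(1-\sigma_1e(x))(1-\sigma_2e(x))$. We call it \emph{normalized} if $|\sigma_i|\le1$ and $|\tau_i|\le1$ for $i=1,2$. Replacing $(\sigma,b)$ by $(r\sigma,rb)$ replaces $\tau_i$ by $r\tau_i$, so this operation preserves normalization for $0\le r\le1$.

\begin{lemma}\label{lem:normal}
Let $H$ have the data \eqref{eq:data}, and put $\Lambda_*=\Lambda\max\{1,|\tau_1|\}$. Then $(H-v_0)/\Lambda_*$ has the same density of states as a normalized operator. If $|\tau_1|\le1$, this operator is $H(\sigma,b)$. If $|\tau_1|>1$, its two pairs of roots are
\begin{equation}\label{eq:dual}
 \{\sigma_1',\sigma_2'\}=\{1/\bar\tau_1,\ \tau_2\},\qquad
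 \{\tau_1',\tau_2'\}=\{\sigma_1/|\tau_1|,\ \sigma_2/|\tau_1|\}.
\end{equation}
\end{lemma}

\begin{proof}
The operators $(H-v_0)/\Lambda$ and $H(\sigma,b)$ have the same $|c|$ and $v$. This proves the first case.

By \eqref{eq:product}, the linear map $T_{st}\mapsto T_{ts}$ reverses products, and it preserves the trace. Hence transposing the array $(c_{st})$ preserves all moments of $dN$. Since $b=-(\tau_1+\tau_2)$ and $\sigma_1\sigma_2=\tau_1\tau_2$, the transpose of \eqref{eq:normal} has hopping $e(-x)(1-\tau_1e(x))(1-\tau_2e(x))$, and its coefficient $c_{01}$ is $-(\sigma_1+\sigma_2)$.

If $|\tau_1|>1$, then $|\tau_2|<1$ and $|1-\tau_1e(x)|=|\tau_1|\,|1-e(x)/\bar\tau_1|$. After division by $|\tau_1|$ we obtain the pair $\sigma'$ in \eqref{eq:dual} and $b'=-(\sigma_1+\sigma_2)/|\tau_1|$. Since $\sigma_1'\sigma_2'=\sigma_1\sigma_2/|\tau_1|^2$, the pair $\tau'$ is as stated.
\end{proof}

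For fixed $\sigma$ and a label $m\alpha+n$, define the monic polynomial
\begin{equation}\label{eq:K}
 K(b)=\prod_{j\in J_m}\Bigl(b+(-1)^n\bigl(\sigma_1\omega^j+\sigma_2\omega^{-j}\bigr)\Bigr).
\end{equation}
Theorem~\ref{thm:main} will be deduced from the following statement.

\begin{theorem}\label{thm:normal}
For a normalized operator $H(\sigma,b)$, the label $m\alpha+n$ is open if and only if $K(b)\ne0$.
\end{theorem}

\subsection{The real cocycle}
Put
\begin{equation}\label{eq:B}
 B_E(x)=\begin{pmatrix}E-v(x)&-1\\ |c(x+\frac\alpha2)|^2&0\end{pmatrix}.
\end{equation}
The entries are trigonometric polynomials, so $B_E$ extends to complex $x$. If $c$ has no real zeros and $E\in\R$, then $A_E=B_E/|c(\cdot+\frac\alpha2)|$ is the usual analytic $\mathrm{SL}(2,\R)$ transfer cocycle. We write $L$ for the top Lyapunov exponent over $x\mapsto x+\alpha$. We use the following published results.
\begin{enumerate}[(F1)]
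\item If $c$ has no real zeros, then $E\notin\Sigma$ if and only if $A_E$ is uniformly hyperbolic. In that case, if the unstable line $\mathsf u:\T\to\mathbb{RP}^1$ has degree $d$, then $N(E)\in\pm d\alpha+\Z$. See \cite{Johnson,Marx,DFZ}.
\item For an analytic $\mathrm{SL}(2,\C)$ cocycle $A$, the one-sided derivatives of the convex function $y\mapsto L(A(\cdot+iy))$ lie in $2\pi\Z$. If this function is affine near $0$ and $L(A)>0$, then $A$ is uniformly hyperbolic. See \cite[Theorems~5 and~6]{Avila}.
\item At an irrational frequency, $L$ is continuous on analytic cocycles with values in all $2\times2$ complex matrices. See \cite[Theorem~1.5]{AJS}.
\end{enumerate}

\subsection{Zero spectral height}
The \emph{height} is $h(E)=\int\log|E-t|\,dN(t)$. It satisfies the Thouless formula
\begin{equation}\label{eq:thouless}
 h(E)=L(B_E),\qquad E\in\C,
\end{equation}
even when $c$ has zeros. To see this, let $P_k(x)$ be the characteristic polynomial of the restriction of $H_x$ to $[0,k-1]$, evaluated at $E$. The $k$-step product of $B_E$ has upper left entry $P_k(x)$. Its other entries are bounded multiples of $P_{k-1}(x)$, $P_{k-1}(x+\alpha)$ and $P_{k-2}(x+\alpha)$. For nonreal $E$ we have $k^{-1}\log|P_k|\to h(E)$ uniformly in $x$, which gives \eqref{eq:thouless}. Both sides are subharmonic in $E$, so they agree everywhere \cite{CS}.

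The next computation follows the method of \cite{Avila,JM}.

\begin{proposition}\label{prop:zero}
For normalized operators, $h(E)$ is jointly continuous in $(\sigma,b,E)$. It vanishes on $\Sigma$, and it is positive and strictly concave on each component of $\R\setminus\Sigma$. Consequently, for a general operator \eqref{eq:H}, $N$ is continuous, and a real $E$ belongs to $\Sigma$ if and only if $h(E)=\log\Lambda_*$.
\end{proposition}

\begin{proof}
Continuity follows from \eqref{eq:thouless} and (F3). Moreover,
\[
 h(E)\ge\tfrac12\int_\T\log|\det B_E|=\int_\T\log|c|=0 .
\]
In particular $dN$ has no atoms. Off the spectrum, $h''(E)=-\int(E-t)^{-2}dN(t)<0$. A nonnegative strictly concave function on an open interval is positive.

Suppose that $|\sigma_1|,|\sigma_2|<1$, and that $E\in\Sigma$ has $h(E)>0$. The function $\Gamma(y)=L(B_E(\cdot+iy))$ is convex and even. For small $|y|$ it equals $L(A_E(\cdot+iy))$, because the holomorphic extension of $\log|c|$ has mean zero on horizontal lines near $\R$. By (F1) and (F2), the right derivative of $\Gamma$ at $0$ is at least $2\pi$. Thus
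\begin{equation}\label{eq:slope}
 \Gamma(y)\ge h(E)+2\pi|y|\qquad(y\in\R).
\end{equation}
On the other hand, put $z=e(x)$ and let $\operatorname{Im}x\to-\infty$. The lower left entry of $B_E$ is $\sigma_1\sigma_2\omega^2z^2+O(|z|)$, so
\[
 \diag(1,\omega^2z)^{-1}B_E(x)\diag(1,z)
 =z\begin{pmatrix}-b&-1\\ \sigma_1\sigma_2&0\end{pmatrix}+O(1).
\]
The constant matrix has eigenvalues $\tau_1,\tau_2$, and hence spectral radius at most one. It follows that $\limsup_{y\to-\infty}(\Gamma(y)-2\pi|y|)\le0$, contradicting \eqref{eq:slope}.

So $h=0$ on $\Sigma$ when $|\sigma_1|,|\sigma_2|<1$. For the remaining normalized operators, approximate by $H(r\sigma,rb)$ with $r\uparrow1$, and use continuity of $h$ and of the spectrum. The last assertion follows from Lemma~\ref{lem:normal}.
\end{proof}

\section{Seed gaps at small coupling}\label{sec:seeds}
Fix $\sigma$ and a label $m\alpha+n$. We need seed gaps for a whole loop of parameters $b$, together with the position of the unstable line.

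\begin{proposition}\label{prop:seed}
Let $\mathcal B\subset\C$ be a compact set on which $K$ does not vanish. For every sufficiently small $r>0$ there is a continuous function $E_r:\mathcal B\to\R$ such that $E_r(b)$ lies in a gap of $H(r\sigma,rb)$ with label $m\alpha+n$.

Suppose in addition that $\mathcal B$ is a circle, and let $\mathsf u(x,b)$ be the unstable line at energy $E_r(b)$. Then the degree of the loop $b\mapsto\mathsf u(0,b)$ is, up to sign, the number of zeros of $K$ inside $\mathcal B$.
\end{proposition}

In this section $c$, $v$ and $B_E$ refer to $H(r\sigma,rb)$, and all errors are uniform in $x\in\R$ and $b\in\mathcal B$. Put
\[
 \ell=|m|,\qquad\eps=-(-1)^n,\qquad E_0=2\eps\cos\pi\ell\alpha=-2\cos\pi(m\alpha+n),
\]
and $p_i(x)=|1-r\sigma_ie(x)|^2$, so that $|c|^2=p_1p_2$. We assign one of these two factors to each direction of hopping. For real parameters $(s,E)$ near $(1,E_0)$, define
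\begin{equation}\label{eq:L}
 (\mathcal Lg)(x)=\eps s\,p_1\bigl(x+\tfrac\alpha2\bigr)g(x+\alpha)
 +\eps s^{-1}p_2\bigl(x-\tfrac\alpha2\bigr)g(x-\alpha)+(v(x)-E)g(x).
\end{equation}
This operator has real coefficients and is tridiagonal in Fourier space.

\begin{lemma}\label{lem:profile}
For small $r>0$ there are real numbers $s=1+O(r^2)$ and $E=E_0+O(r^2)$, and a function $g(x)=e(-\ell x/2)+O(r)$ with $g(x+1)=(-1)^\ell g(x)$, all continuous in $b$, such that
\begin{equation}\label{eq:residual}
 \mathcal Lg=r^\ell\gamma_0\,e(\ell x/2)+O(r^{\ell+1}),\qquad
 \gamma_0=\frac{K(b)}{\prod_{k=1}^{\ell-1}\bigl(-4\eps\sin\pi k\alpha\,\sin\pi(\ell-k)\alpha\bigr)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_k(x)=e((k-\ell/2)x)$. Expanding \eqref{eq:L} gives
\[
 \mathcal L\phi_k=d_k\phi_k+r\beta_k\phi_{k+1}+r\beta_k'\phi_{k-1},
\]
where
\begin{align*}
 d_k&=\eps s(1+r^2|\sigma_1|^2)\omega^{2k-\ell}+\eps s^{-1}(1+r^2|\sigma_2|^2)\omega^{\ell-2k}-E,\\
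 \beta_k&=b-\eps s\,\sigma_1\omega^{2k+1-\ell}-\eps s^{-1}\sigma_2\omega^{\ell-2k-1},\\
 \beta_k'&=\bar b-\eps s\,\bar\sigma_1\omega^{2k-1-\ell}-\eps s^{-1}\bar\sigma_2\omega^{\ell-2k+1}.
\end{align*}
A superscript $0$ denotes the value at $(r,s,E)=(0,1,E_0)$. Then
\begin{equation}\label{eq:base}
 d_k^0=4\eps\sin\pi k\alpha\,\sin\pi(\ell-k)\alpha,\qquad\prod_{k=0}^{\ell-1}\beta_k^0=K(b).
\end{equation}
Since $\alpha$ is irrational, $d_k^0$ vanishes only for $k=0$ and $k=\ell$.

\smallskip\noindent\emph{Finite cancellation.}
Let $I=\{-\ell,\dots,\ell-1\}$. We seek $g=\sum_{k\in I}g_k\phi_k$ with $g_0=1$, and with $g_k=0$ off $I$, such that
\begin{equation}\label{eq:system}
 d_kg_k+r\beta_{k-1}g_{k-1}+r\beta_{k+1}'g_{k+1}=0\qquad(k\in I).
\end{equation}
The equations with $k\ne0$ form a linear system whose diagonal part is invertible. A Neumann series solves it, smoothly in $(r,s,E,b)$. Each off-diagonal step carries a factor $r$ and changes the index by one, so $g_k=O(r^{|k|})$.

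The remaining complex equation has the form $d_0+O(r^2)=0$. At $(0,1,E_0)$,
\[
 \partial_Ed_0=-1,\qquad\partial_sd_0=-2i\eps\sin\pi\ell\alpha ,
\]
and these numbers are linearly independent over $\R$. The implicit function theorem gives real solutions $s=1+O(r^2)$ and $E=E_0+O(r^2)$, uniformly and continuously for $b\in\mathcal B$.

\smallskip\noindent\emph{The resonant coefficient.}
For $1\le k\le\ell-1$, equation \eqref{eq:system} gives
\[
 g_k=-r(\beta_{k-1}^0/d_k^0)\,g_{k-1}+O(r^{k+1}).
\]
Only the two modes adjacent to $I$ survive in $\mathcal Lg$:
\[
 \mathcal Lg=r\beta_{\ell-1}g_{\ell-1}\phi_\ell+r\beta'_{-\ell}g_{-\ell}\phi_{-\ell-1}.
\]
The second term is $O(r^{\ell+1})$. By \eqref{eq:base}, the first is $r^\ell\gamma_0\phi_\ell+O(r^{\ell+1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
Take $s,E,g$ from Lemma~\ref{lem:profile}, and set $E_r(b)=E$.

\smallskip\noindent\emph{The frame.}
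Put
\[
 \Phi(x)=\begin{pmatrix}g(x)\\ \eps s^{-1}p_2(x-\frac\alpha2)g(x-\alpha)\end{pmatrix},\qquad
 \widehat B(x)=\frac{B_E(x)}{\eps s\,p_1(x+\frac\alpha2)} .
\]
The real matrix $\widehat B$ has the same projective action as $A_E$. With $\mathbf e_1=(1,0)^T$, equations \eqref{eq:B}, \eqref{eq:L} and \eqref{eq:residual} give
\[
 \widehat B(x)\Phi(x)=\Phi(x+\alpha)-\eps r^\ell\gamma_0\,e(\ell x/2)\mathbf e_1+O(r^{\ell+1}).
\]
We have $\Phi=\Phi_0+O(r)$, where $\Phi_0(x)=e(-\ell x/2)(1,\eps\omega^\ell)^T$. A direct computation shows that
\[
 e(\ell x/2)\mathbf e_1=\frac{i}{2\sin\pi\ell\alpha}
 \Bigl(e(\ell x)\Phi_0(x+\alpha)-\overline{\Phi_0(x+\alpha)}\Bigr).
\]
Therefore, with $\gamma=i\eps\gamma_0/(2\sin\pi\ell\alpha)$,
\[
 \widehat B(x)\Phi(x)=\bigl(1-r^\ell\gamma\,e(\ell x)\bigr)\Phi(x+\alpha)
 +r^\ell\gamma\,\overline{\Phi(x+\alpha)}+O(r^{\ell+1}).
\]
The oscillating factor is removed by passing to
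\[
 \Psi(x)=\Bigl(1+\frac{r^\ell\gamma\,e(\ell x)}{1-\omega^{2\ell}}\Bigr)\Phi(x).
\]
Since $2\ell\ge\ell+1$, we obtain
\begin{equation}\label{eq:Psi}
 \widehat B(x)\Psi(x)=\Psi(x+\alpha)+r^\ell\gamma\,\overline{\Psi(x+\alpha)}+O(r^{\ell+1}).
\end{equation}

\smallskip\noindent\emph{An invariant cone.}
Define real-linear maps $\C\to\R^2$ by
\[
 F_x\zeta=\re\bigl(\zeta\Psi(x)\bigr),\qquad F^0\zeta=\re\bigl(\zeta\,(1,\eps\omega^\ell)^T\bigr).
\]
The map $F^0$ is invertible because $\omega^\ell\notin\R$. Also $F_{x+1}=(-1)^\ell F_x$ and
\begin{equation}\label{eq:frame}
 F_x\zeta=F^0\bigl(e(-\ell x/2)\zeta\bigr)+O(r|\zeta|).
\end{equation}
Thus $F_x$ and its inverse are uniformly bounded. By \eqref{eq:Psi},
\[
 F_{x+\alpha}^{-1}\widehat B(x)F_x\zeta=\zeta+r^\ell\,\overline{\gamma\zeta}+O(r^{\ell+1}|\zeta|).
\]
In the coordinates $\zeta=e^{-i(\arg\gamma)/2}(X+iY)$ this map is
\[
 \diag\bigl(1+r^\ell|\gamma|,\ 1-r^\ell|\gamma|\bigr)+O(r^{\ell+1}).
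\]
Since $|\gamma|$ is bounded below on $\mathcal B$, for small $r$ the map sends the double cone
\[
 \{|Y|\le|X|\}=\{\re(\gamma\zeta^2)\ge0\}
\]
strictly into itself. By the cone criterion, $A_E$ is uniformly hyperbolic, and its unstable line lies in the image of this cone under $F_x$. By (F1), $E$ lies outside the spectrum.

\smallskip\noindent\emph{The two degrees.}
Identify $\mathbb{RP}^1$ with the unit circle by $F^0(\R\zeta)\mapsto\zeta^2/|\zeta|^2$. By \eqref{eq:frame}, the unstable line satisfies
\[
 \bigl|\arg\bigl(\mathsf u(x,b)\,e(\ell x)\,\gamma(b)\bigr)\bigr|\le\tfrac\pi2+O(r)<\pi .
\]
So $\mathsf u$ is homotopic to $e(-\ell x)\,\overline{\gamma(b)}/|\gamma(b)|$. Since $\gamma$ is a nonzero constant multiple of $K$, the argument principle gives the claimed degree in $b$.

The degree in $x$ is $-\ell$. By (F1), $N(E_r(b))$ belongs to the discrete set $\pm\ell\alpha+\Z$. As $r\to0$, the function $N$ converges uniformly to the continuous integrated density of states of the free Laplacian. The latter takes the value $m\alpha+n$ at $E_0$. Hence $N(E_r(b))=m\alpha+n$ for all small $r$ and all $b\in\mathcal B$.
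\end{proof}

\section{Monotonicity of the height function}\label{sec:mono}
Let $\mathscr H=L^2(\mathcal A,\tr)$, with $\langle X,Y\rangle=\tr(X^*Y)$, and let $\Omega$ be the vector given by the identity. The algebra acts by left multiplication, and the vectors $e_{jk}=T_{jk}\Omega$ form an orthonormal basis. Following \cite{BF,BFL}, define the \emph{sector parity} by
\[
 Ze_{jk}=\sgn(jk)\,e_{jk},\qquad\sgn0=0 .
\]
It is a self-adjoint contraction, and $Z\Omega=0$.

\subsection{Conservation of sector parity}
The following is \cite[Section~4.3]{BFL} with arbitrary complex amplitudes.

\begin{lemma}\label{lem:parity}
Let $H$ be any operator of the form \eqref{eq:stencil}, and let $\mathcal V$ be the closure of $\{P(H)\Omega:P\text{ a polynomial}\}$. Then
\begin{equation}\label{eq:conserve}
 \langle Z\varphi,H\psi\rangle=\langle H\varphi,Z\psi\rangle\qquad
 \text{for all }\varphi,\psi\in\mathcal V\cap\Omega^\perp .
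\end{equation}
\end{lemma}

\begin{proof}
Let $H_+$ and $H_-$ be half the sum and half the difference of left and right multiplication by $H$. Both are bounded and self-adjoint. On $\mathcal V$ we have $H_+=H$ and $H_-=0$. By \eqref{eq:product},
\begin{align*}
 H_+e_{jk}&=\sum_{s,t}c_{st}\cos\bigl(\pi\alpha(sk-tj)\bigr)e_{j+s,k+t},\\
 H_-e_{jk}&=i\sum_{s,t}c_{st}\sin\bigl(\pi\alpha(sk-tj)\bigr)e_{j+s,k+t}.
\end{align*}
Let $\Pi$ be the projection onto the closed span of the $e_{jk}$ with $jk=0$. Since $|s|,|t|\le1$, no hop joins two different open quadrants. Hence
\begin{equation}\label{eq:comm}
 ZH_+-H_+Z=ZH_+\Pi-\Pi H_+Z .
\end{equation}

We evaluate $ZH_+$ on the axes. For $k\ne0$, we have $\sgn(s(k+t))=s\sgn k$ unless $k+t=0$. The same remark applies to the other axis. Therefore, for $k\neq0$ and $j\ne0$,
\begin{align*}
 ZH_+e_{0k}&=-i\sgn(k)\cot(\pi\alpha k)\,H_-e_{0k}+Ce_{0k},\\
 ZH_+e_{j0}&=i\sgn(j)\cot(\pi\alpha j)\,H_-e_{j0}+Ce_{j0}.
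\end{align*}
Here $C$ corrects for the hops from one axis to the other. It vanishes on all basis vectors except the four with $|j|+|k|=1$, where
\[
 Ce_{0k}=-\cos(\pi\alpha)\sum_{s=\pm1}sk\,c_{s,-k}\,e_{s0},\qquad
 Ce_{j0}=-\cos(\pi\alpha)\sum_{t=\pm1}jt\,c_{-j,t}\,e_{0t}.
\]
The relation $c_{-s,k}=\overline{c_{s,-k}}$ says exactly that $C=C^*$.

Let $\varphi,\psi$ be polynomial vectors orthogonal to $\Omega$. They are finite combinations of basis vectors other than $e_{00}$. Since $H_-\varphi=0$, every cotangent term pairs to zero with $\varphi$. Thus
\[
 \langle\varphi,ZH_+\Pi\psi\rangle=\langle\varphi,C\psi\rangle .
\]
Exchanging $\varphi$ and $\psi$ gives $\langle\varphi,\Pi H_+Z\psi\rangle=\langle C\varphi,\psi\rangle$. These two numbers are equal, so \eqref{eq:comm} yields \eqref{eq:conserve}. The general case follows by density.
\end{proof}

\subsection{The derivative at a height maximum}
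Fix $(\sigma,b)$. Write $H_r=H(r\sigma,rb)$, and let $\Sigma_r$ and $h_r$ be its spectrum and height.

\begin{proposition}\label{prop:mono}
If $r>0$, $E\in\R\setminus\Sigma_r$ and $\partial_Eh_r(E)=0$, then $0\le r\,\partial_rh_r(E)\le2$.
\end{proposition}

\begin{proof}
By \eqref{eq:normal}, the coefficient of $T_{st}$ in $H_r$ is $r^{1+st}c_{st}$. Since $st=\sgn(st)$ for $|s|,|t|\le1$,
\[
 r(\partial_rH_r)\Omega=(I+Z)H_r\Omega .
\]
Put $R=(E-H_r)^{-1}$ and $\psi=R\Omega\in\mathcal V$. The hypothesis says that $\langle\Omega,\psi\rangle=\tr R=0$. Also $H_r\psi=E\psi-\Omega$, so $\langle\psi,H_r\Omega\rangle=-1$. Differentiating $h_r(E)=\tr\log|E-H_r|$ gives
\begin{equation}\label{eq:derivative}
 r\,\partial_rh_r(E)=-\langle\psi,(I+Z)H_r\Omega\rangle=1-\langle Z\psi,H_r\Omega\rangle .
\end{equation}

The vector $w=\Omega-R\psi/\|\psi\|^2$ belongs to $\mathcal V$. It is orthogonal to $\Omega$, because $\langle\Omega,R\psi\rangle=\|\psi\|^2$. Lemma~\ref{lem:parity} and $Z\Omega=0$ give
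\[
 \langle Z\psi,(H_r-E)w\rangle=\langle(H_r-E)\psi,Zw\rangle=-\langle\Omega,Zw\rangle=0 .
\]
But $(H_r-E)w=(H_r-E)\Omega+\psi/\|\psi\|^2$, and $\langle Z\psi,\Omega\rangle=0$. Hence $\langle Z\psi,H_r\Omega\rangle=-\langle Z\psi,\psi\rangle/\|\psi\|^2$, and \eqref{eq:derivative} becomes
\[
 r\,\partial_rh_r(E)=1+\frac{\langle Z\psi,\psi\rangle}{\|\psi\|^2}\in[0,2].\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proposition}[Persistence]\label{prop:persist}
Let $H(\sigma,b)$ be normalized and $0<r_0\le1$. A label that is open for $H_{r_0}$ is open for $H_r$ for all $r\in[r_0,1]$.
\end{proposition}

\begin{proof}
By stability of labels, the set of $r$ for which the label is open is an open set. If the claim fails, there is a smallest $r_1\in(r_0,1]$ at which the label is collapsed.

For $r_0\le r<r_1$, there is exactly one gap with this label. By Proposition~\ref{prop:zero}, $h_r$ vanishes at its endpoints and has a unique critical point $E(r)$ inside it, with $h_r(E(r))>0$. Since $\partial_E^2h_r<0$, the implicit function theorem and stability of labels show that $E(r)$ is smooth. By Proposition~\ref{prop:mono},
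\[
 \frac d{dr}h_r(E(r))=(\partial_rh_r)(E(r))\ge0 .
\]
The energies $E(r)$ are bounded. Let $E_*$ be an accumulation point as $r\uparrow r_1$. By continuity, $h_{r_1}(E_*)\ge h_{r_0}(E(r_0))>0$. Proposition~\ref{prop:zero} then gives $E_*\notin\Sigma_{r_1}$. By stability, $E_*$ carries the given label, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:normal}: open labels}\label{subsec:open}
Suppose that $K(b)\ne0$. Proposition~\ref{prop:seed} with $\mathcal B=\{b\}$ opens the label for $H_r$ with $r$ small. Proposition~\ref{prop:persist} carries it to $r=1$.\qed

\subsection{Proof of Theorem~\ref{thm:normal}: collapsed labels}
Suppose that $H(\sigma,b_0)$ is normalized, that $K(b_0)=0$, and that the label is nevertheless open. We enclose $b_0$ by a loop of open gaps and compare two computations of a degree.

The expression \eqref{eq:K} is homogeneous in $(\sigma,b)$, and labels are stable. After multiplying $(\sigma,b_0)$ by a number slightly smaller than $1$, we may therefore assume that $|\sigma_i|<1$ and $|\tau_i|<1$ for $i=1,2$. Keep $\sigma$ fixed. Choose a closed disc $\Delta$ centered at $b_0$, so small that:
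\begin{itemize}
\item for every $b\in\Delta$, the operator $H(\sigma,b)$ is normalized and the label is open;
\item $K$ has no zeros on $\partial\Delta$.
\end{itemize}
Apply Proposition~\ref{prop:seed} with $\mathcal B=\partial\Delta$, and fix an admissible $r_0\in(0,1)$. By Proposition~\ref{prop:persist}, the label is open for $H(r\sigma,rb)$ at every point $(r,b)$ of
\[
 \mathcal Y=\bigl(\{1\}\times\Delta\bigr)\cup\bigl([r_0,1]\times\partial\Delta\bigr).
\]
The set $\mathcal Y$ is a topological disc with boundary $\{r_0\}\times\partial\Delta$. Denote the gap at $(r,b)$ by $G(r,b)$.

An energy in $G(r,b)$ lies in $G(r',b')$ for all nearby $(r',b')$, and the gaps are intervals. A partition of unity thus gives a continuous function $E:\mathcal Y\to\R$ with $E(r,b)\in G(r,b)$. The hopping has no real zeros anywhere on $\mathcal Y$, so all the corresponding cocycles are uniformly hyperbolic by (F1). Their unstable lines at $x=0$ define a continuous map $\mathcal Y\to\mathbb{RP}^1$. Its restriction to the boundary of $\mathcal Y$ has degree zero.

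On that boundary, interpolate linearly between $E(r_0,b)$ and the seed energy $E_{r_0}(b)$. The interpolation stays in $G(r_0,b)$, so it does not change the degree. By Proposition~\ref{prop:seed}, the degree is therefore, up to sign, the number of zeros of $K$ in $\Delta$. This number is positive because $K(b_0)=0$. The contradiction proves that the label is collapsed.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
For a normalized operator, the $j$th factor of \eqref{eq:K} vanishes if and only if
\[
 \tau_1+\tau_2=(-1)^n(\sigma_1\omega^j+\sigma_2\omega^{-j}).
\]
Since $\tau_1\tau_2=\sigma_1\sigma_2$, this is equivalent to the equality of unordered pairs
\begin{equation}\label{eq:pairs}
 \{\tau_1,\tau_2\}=\{(-1)^n\omega^j\sigma_1,\ (-1)^n\omega^{-j}\sigma_2\}.
\end{equation}
The two pairs have the same product. So they coincide as soon as they share a nonzero element. Recall also that $J_m=-J_m$.

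Now take a general operator, and apply Lemma~\ref{lem:normal} and Theorem~\ref{thm:normal}.

If $\tau_1=0$, then $b=0$, and \eqref{eq:pairs} forces $\sigma_1=\sigma_2=0$. This would make $|c|$ and $v$ constant, which is excluded. So all labels are open, in agreement with \eqref{eq:res}.

If $0<|\tau_1|\le1$, then $\tau^\flat=\tau_1$. Equation \eqref{eq:pairs} holds for some $j\in J_m$ exactly when \eqref{eq:res} holds.

If $|\tau_1|>1$, use \eqref{eq:pairs} for the data \eqref{eq:dual}, where $\sigma_1'=1/\bar\tau_1\neq0$. The label is collapsed if and only if $\sigma_i/|\tau_1|=(-1)^n\omega^j/\bar\tau_1$ for some $i$ and some $j\in J_m$. This says that $\tau_1/|\tau_1|=(-1)^n\omega^{-j}\sigma_i$, which is again \eqref{eq:res}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:cantor}]
Since $\omega^j$ is real only for $j=0$, for each $i$ the equation in \eqref{eq:res} determines $j$ and the parity of $n$. In turn, $j$ determines the parity of $m$. Hence collapsed labels occur in at most two parity classes.

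The labels in any one class are dense in $(0,1)$. If $\Sigma$ contained an interval, then $N$ would be continuous and strictly increasing there. It would take an open label at an interior point of that interval, which is impossible. Finally, $\Sigma$ has no isolated points, because it is the support of a measure without atoms.
\end{proof}

\section{Quantum walks and planar lattices}\label{sec:walk}

\subsection{Proof of Theorem~\ref{thm:walk}}
After a shift of the phase, we may assume that $f(x)=\mu_0+\mu_1\cos2\pi x$. Write $f_k=f(x+k\alpha)$.

\smallskip\noindent\emph{Reduction to a Jacobi operator.}
As in \cite[Section~4.1]{BFL}, let $X$ be the spin flip, and factor $W=R_1R_2$ with
\[
 R_1=S_\lambda X,\qquad R_2=XQ=\begin{pmatrix}f&\bar\varrho\\ \varrho&-f\end{pmatrix}.
\]
Both factors are self-adjoint unitaries. The operator $R_1$ acts on the ordered pair $(\delta_k^-,\delta_{k+1}^+)$ by $\left(\begin{smallmatrix}\lambda'&\lambda\\ \lambda&-\lambda'\end{smallmatrix}\right)$. Its eigenvectors for the eigenvalues $+1$ and $-1$ are
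\[
 \chi_k=\frac{\delta_k^-+a\delta_{k+1}^+}{\sqrt{1+a^2}},\qquad
 \chi_k'=\frac{-a\delta_k^-+\delta_{k+1}^+}{\sqrt{1+a^2}} .
\]
The operator $\re W=\frac12(R_1R_2+R_2R_1)$ commutes with $R_1$. On the two eigenspaces it equals the compression of $R_2$ and of $-R_2$, respectively.

In these bases, $(a+a^{-1})\re W$ is a direct sum of two Jacobi matrices. In both, the hopping between sites $k$ and $k+1$ has modulus $(1-f_{k+1}^2)^{1/2}$. Their diagonal entries are $af_{k+1}-a^{-1}f_k$ and $af_k-a^{-1}f_{k+1}$. Since $f$ is even, reflecting the lattice and the phase exchanges the two families, up to a diagonal unitary. Hence both have the spectrum $\Sigma$ and the integrated density of states $N$ of the operator \eqref{eq:H} with
\begin{equation}\label{eq:walkdata}
 |c|^2=1-f^2,\qquad v(x)=af\bigl(x+\tfrac\alpha2\bigr)-a^{-1}f\bigl(x-\tfrac\alpha2\bigr).
\end{equation}
The identity $R_1WR_1=W^*$ makes the spectrum of $W$ and the measure $\nu$ invariant under complex conjugation. So, with $E=(a+a^{-1})\cos\theta$, the point $e^{i\theta}$ is in the spectrum of $W$ if and only if $E\in\Sigma$. For $0<\theta<\pi$,
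\begin{equation}\label{eq:labels}
 \rho(\theta)=\frac{1-N(E)}2,\qquad\rho(2\pi-\theta)=\frac{1+N(E)}2 .
\end{equation}

By the definition of $\kappa_\pm$,
\begin{equation}\label{eq:factor}
 1\pm f(x)=\frac{\mu_1}{2\kappa_\pm}\,|1\pm\kappa_\pm e(x)|^2 .
\end{equation}
The data \eqref{eq:data} of \eqref{eq:walkdata} are therefore
\[
 \Lambda=\frac{\mu_1}{2\sqrt{\kappa_+\kappa_-}},\qquad
 \{\sigma_1,\sigma_2\}=\{\kappa_-,-\kappa_+\},\qquad
 b=\sqrt{\kappa_+\kappa_-}\,\bigl(a\omega-a^{-1}\omega^{-1}\bigr).
\]
It follows that
\[
 \tau_1=\sqrt{\kappa_+\kappa_-}\,a^{-1}\omega^{-1},\qquad
 \tau_2=-\sqrt{\kappa_+\kappa_-}\,a\omega,\qquad\tau^\flat=\kappa_0\omega^{-1}.
\]

\smallskip\noindent\emph{Nonzero winding.}
Let $\rho_*=(m\alpha+q)/2\in(0,1)$, with $m\ne0$ and $q\in\Z$. By \eqref{eq:labels}, this value is open if and only if the label $|1-2\rho_*|=\pm(m\alpha+q-1)$ is open. For this label, $n\equiv q-1\pmod2$.

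Since the $\sigma_i$ are real, \eqref{eq:res} forces $j=-1$, and $-1\in J_m$ exactly when $m$ is even. With $j=-1$, condition \eqref{eq:res} reads $\kappa_0=\kappa_+$ for odd $n$, and $\kappa_0=\kappa_-$ for even $n$. This proves (i) and (ii) for $m\ne0$.

\smallskip\noindent\emph{Zero winding.}
The value $0$ is open if and only if $1$ is not in the spectrum of $W$, that is, if and only if $E_+=a+a^{-1}\notin\Sigma$. Put $U=a(1-f)$ and $V=a^{-1}(1+f)$, and let the subscripts $\pm$ denote evaluation at $x\pm\frac\alpha2$. Then $E_+-v=U_++V_-$ and $|c|^2=UV$, so
\[
 \begin{pmatrix}1&0\\V_+&1\end{pmatrix}^{-1}B_{E_+}(x)\begin{pmatrix}1&0\\V_-&1\end{pmatrix}
 =\begin{pmatrix}U_+&-1\\0&V_+\end{pmatrix}.
\]
By \eqref{eq:thouless} and \eqref{eq:factor},
\[
 h(E_+)=\max\Bigl\{\int_\T\log U,\ \int_\T\log V\Bigr\}
 =\log\Lambda+\log\max\Bigl\{\frac{\kappa_+}{|\tau_1|},\frac{|\tau_1|}{\kappa_+}\Bigr\}.
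\]
By Proposition~\ref{prop:zero}, $E_+\in\Sigma$ if and only if the last maximum equals $\max\{1,|\tau_1|\}$. For $|\tau_1|\le1$ this means $|\tau_1|=\kappa_+$. For $|\tau_1|>1$ it means $\kappa_+=1$. In both cases the condition is $\kappa_0=\kappa_+$.

The value $1/2$ corresponds in the same way to the energy $-E_+$. Replacing $f$ by $-f$ in \eqref{eq:walkdata} changes $\Sigma$ to $-\Sigma$ and exchanges $\kappa_+$ with $\kappa_-$. This gives (ii) for $m=0$.\qed

\subsection{Proof of Corollary~\ref{cor:lattices}}
(i) Here $c_{1,-1}=\lambda_1$, $c_{11}=\lambda_3$, $c_{10}=\lambda_2$ and $c_{01}=1$. The transposition in the proof of Lemma~\ref{lem:normal} exchanges only the last two, so we may take $c_{10}=M$ and $c_{01}=\mu$. Exchanging $\lambda_1$ and $\lambda_3$ preserves $|c|$, so we may also take $\lambda_1\ge\lambda_3$.

For $u\ge0$, let $\mathcal R(u)$ be the largest modulus of a root of $X^2-uX+\lambda_1\lambda_3$. This function is nondecreasing, and $\mathcal R(\lambda_1+\lambda_3)=\lambda_1$. Put $\Lambda=\mathcal R(\max\{M,\lambda_1+\lambda_3\})$ and $z=e(x)$. Then
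\[
 c=\begin{cases}
 \Lambda z^{-1}(1+\xi_1z/\Lambda)(1+\xi_2z/\Lambda),&M\le\lambda_1+\lambda_3,\\
 \Lambda(1+\lambda_1z^{-1}/\Lambda)(1+\lambda_3z/\Lambda),&M\ge\lambda_1+\lambda_3 .
 \end{cases}
\]
In the second case $\{\xi_1,\xi_2\}=\{\lambda_1,\lambda_3\}$. So in both cases $\sigma_i=-\xi_i/\Lambda$ and $b=\mu/\Lambda$. Monotonicity of $\mathcal R$ gives $|\sigma_i|\le1$ and $|\tau_1|=\mathcal R(\mu)/\Lambda\le1$. Theorem~\ref{thm:normal} therefore applies, and the $j$th factor of $K(b)$ vanishes exactly when $\xi_1\omega^j+\xi_2\omega^{-j}=(-1)^n\mu$.

(ii) By \eqref{eq:product}, $T_{0,-1}T_{10}=\omega T_{1,-1}$. Hence $D^*D$ has the form \eqref{eq:H}, with $c(x)=t_1t_2+\omega t_2t_3e(-x)$ and $c_{01}=t_1t_3$. Its data are
\[
 \Lambda=t_1t_2,\qquad\sigma=\bigl(-\omega^{-1}t_3/t_1,\ 0\bigr),\qquad\tau^\flat=\tau_1=-t_3/t_2 .
\]
Condition \eqref{eq:res} becomes $t_1/t_2=(-1)^n\omega^{j-1}$. This holds exactly when $t_1=t_2$, $j=1$ and $n$ is even. Finally, $1\in J_m$ exactly when $m$ is even.\qed

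\begin{thebibliography}{99}
\bibitem{AEG} A. Agazzi, J.-P. Eckmann and G. M. Graf, \emph{The colored Hofstadter butterfly for the honeycomb lattice}, J. Stat. Phys. 156 (2014), 417--426.
\bibitem{Avila} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015), 1--54.
\bibitem{AJ09} A. Avila and S. Jitomirskaya, \emph{The Ten Martini Problem}, Ann. of Math. 170 (2009), 303--342.
\bibitem{AJ10} A. Avila and S. Jitomirskaya, \emph{Almost localization and almost reducibility}, J. Eur. Math. Soc. 12 (2010), 93--131.
\bibitem{AJM} A. Avila, S. Jitomirskaya and C. A. Marx, \emph{Spectral theory of extended Harper's model and a question by Erd\H os and Szekeres}, Invent. Math. 210 (2017), 283--339.
\bibitem{AJS} A. Avila, S. Jitomirskaya and C. Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014), 1915--1935.
\bibitem{AYZ} A. Avila, J. You and Q. Zhou, \emph{Dry Ten Martini problem in the non-critical case}, arXiv:2306.16254.
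\bibitem{AKY} J. E. Avron, O. Kenneth and G. Yehoshua, \emph{A study of the ambiguity in the solutions to the Diophantine equation for Chern numbers}, arXiv:1308.3334.
\bibitem{BHJ} S. Becker, R. Han and S. Jitomirskaya, \emph{Cantor spectrum of graphene in magnetic fields}, Invent. Math. 218 (2019), 979--1041.
\bibitem{Bel} J. Bellissard, \emph{Gap labelling theorems for Schr\"odinger operators}, in: From Number Theory to Physics, Springer, 1992, 538--630.
\bibitem{BF} D. S. Borgnia and M. Faust, preprint on the Dry Ten Martini Problem for the critical almost Mathieu operator (2026), cited here as described in \cite{BFL,GJY}.
\bibitem{BFL} D. S. Borgnia, M. Faust and L. Li, \emph{Persistence of unitary almost Mathieu operator gaps: Ten dry Martinis, five on the rim}, arXiv:2610.42120.
\bibitem{CFO} C. Cedzich, J. Fillman and D. C. Ong, \emph{Almost everything about the unitary almost Mathieu operator}, Comm. Math. Phys. 403 (2023), 745--794.
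\bibitem{CL} C. Cedzich and L. Li, \emph{Twenty dry Martinis for the unitary almost-Mathieu operator}, Ergodic Theory Dynam. Systems 46 (2026), 903--920.
\bibitem{CEY} M.-D. Choi, G. A. Elliott and N. Yui, \emph{Gauss polynomials and the rotation algebra}, Invent. Math. 99 (1990), 225--246.
\bibitem{CS} W. Craig and B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. 50 (1983), 551--560.
\bibitem{DFZ} D. Damanik, J. Fillman and Z. Zhang, \emph{Johnson--Schwartzman gap labelling for ergodic Jacobi matrices}, J. Spectr. Theory 13 (2023), 297--318.
\bibitem{Ge} L. Ge, \emph{The Dry Ten Martini Problem for subcritical Type I operators}, arXiv:2609.37438.
\bibitem{GJY} L. Ge, S. Jitomirskaya and J. You, \emph{The Supercritical Ten Martini Problem}, arXiv:2611.13068.
\bibitem{Han} R. Han, \emph{Dry Ten Martini problem for the non-self-dual extended Harper's model}, Trans. Amer. Math. Soc. 370 (2018), 197--217.
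\bibitem{HLH} G. Herzberg and H. C. Longuet-Higgins, \emph{Intersection of potential energy surfaces in polyatomic molecules}, Discuss. Faraday Soc. 35 (1963), 77--82.
\bibitem{JM} S. Jitomirskaya and C. A. Marx, \emph{Analytic quasi-periodic cocycles with singularities and the Lyapunov exponent of extended Harper's model}, Comm. Math. Phys. 316 (2012), 237--267.
\bibitem{Johnson} R. Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986), 54--78.
\bibitem{LWWZ} X. Li, D. Wang, Z. Wang and Q. Zhou, \emph{Acceleration and gap collapse: Effective dispersion in quasiperiodic Schr\"odinger operators}, arXiv:2611.35528.
\bibitem{LXZ} X. Li, D. Xu and Q. Zhou, \emph{Monotonicity, global symplectification and the stability of Dry Ten Martini Problem}, arXiv:2601.02222.
\bibitem{MW} W. Magnus and S. Winkler, \emph{Hill's Equation}, Interscience, 1966.
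\bibitem{Marx} C. A. Marx, \emph{Dominated splittings and the spectrum of quasi-periodic Jacobi operators}, Nonlinearity 27 (2014), 3059--3072.
\bibitem{Puig} J. Puig, \emph{Cantor spectrum for the almost Mathieu operator}, Comm. Math. Phys. 244 (2004), 297--309.
\bibitem{Simon} B. Simon, \emph{Almost periodic Schr\"odinger operators: a review}, Adv. in Appl. Math. 3 (1982), 463--490.
\bibitem{Thouless} D. J. Thouless, \emph{Bandwidths for a quasiperiodic tight-binding model}, Phys. Rev. B 28 (1983), 4272--4276.
\end{thebibliography}
\end{document}
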